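\documentclass{article}
\usepackage{amsmath, amsthm, amssymb}
\usepackage{mathrsfs}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introstable}{Theorem~\ref{thm:stable}}
\newtheorem*{introgap}{Theorem~\ref{thm:gap}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\Mg}{\mathcal{M}_g}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sR}{\mathscr{R}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sV}{\mathscr{V}}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Pic}{Pic}
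\DeclareMathOperator{\Spec}{Spec}

\begin{document}

\title{Stability of the higher conormal bundles of a general canonical curve}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}
\label{sec:introduction}

Let $C$ be a smooth, projective, connected curve of genus $g\geq 3$ over an algebraically closed field of characteristic zero, with canonical bundle $\omega_C$. For a line bundle $L$ on $C$ and an integer $k\geq 0$, write $P^k(L)$ for the bundle of principal parts of $L$ of order $k$, and put
\[
R^k(L) = \ker\big(H^0(C,L)\otimes \sO_C \to P^k(L)\big).
\]
These are the \emph{higher conormal bundles} of Ein and Lazarsfeld~\cite{EL}. If $L$ embeds $C$ in projective space with normal bundle $N_C$, then $R^1(L) = N_C^\vee\otimes L$. For any $k$, the fiber of $R^k(L)$ at a general point consists of the linear forms vanishing on the $k$th osculating space there. The \emph{slope} of a vector bundle $E$ is $\mu(E)=\deg E/\rk E$, and $E$ is \emph{stable} (respectively \emph{semistable}) if $\mu(S)<\mu(E)$ (respectively $\mu(S)\leq\mu(E)$) for every proper nonzero subbundle $S$.

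Ein and Lazarsfeld conjectured that $R^k(L)$ is semistable once the degree of $L$ is large in terms of $g$ and $k$. The canonical bundle lies far outside that range, and for it only the first two orders have been understood. The bundle $R^0(\omega_C)$ is stable unless $C$ is hyperelliptic~\cite{PR}. For a general curve of genus $g\geq 7$, the bundle $R^1(\omega_C)$ is semistable~\cite{CLV}, and Aprodu, Farkas and Ortega conjectured that it is stable~\cite{AFO}. For a fixed $k\geq 2$ and large $g$, even the semistability of $R^k(\omega_C)$ appears to have been open. In this article we prove stability in every order, for a general curve of large genus.

\begin{introstable}
  Let $k\geq 1$ and $g\geq 100(k+2)^6$. If $C$ is a general complex curve of genus $g$, then $R^k(\omega_C)$ is stable.
\end{introstable}

The bundle in question has rank $g-k-1$ and degree $-(k+1)(k+2)(g-1)$. Stability therefore requires a subbundle of rank $r$ to have degree below $-(k+1)(k+2)r$ by an amount which is bounded in terms of $k$. For subbundles of rank at most $g/2$, we obtain a margin which grows linearly with the genus.

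\begin{introgap}
  Let $k$, $g$ and $C$ be as in the previous theorem. Every subbundle $S\subset R^k(\omega_C)$ of rank $r$, with $1\leq r\leq g/2$, satisfies
  \[
  \deg S \leq -(k+1)(k+2)\,r-\frac g4.
  \]
\end{introgap}

Taking $k=1$ in the first theorem gives the conjecture of Aprodu, Farkas and Ortega for $g\geq 72900$. We prove nothing about genera below the stated bound.

The proof has an arithmetic part and a geometric part. Over the function field of $\Mg$, every line bundle on the generic curve is a power of the canonical class. A destabilizing subbundle which is uniquely determined is rational over this field, and so its degree is divisible by $2g-2$. This keeps its degree well away from the degree of $R^k(\omega_C)$ itself. We then specialize to a totally degenerate curve, the union of two copies of $\Pro^1$ meeting in $g+1$ points. Each node turns the jet condition into a point of multiplicity $k+1$ on $\Pro^1\times\Pro^1$. Because the generic curve has large gonality, the subbundle nearly fills a trivial bundle $U\otimes\sO_C$. Counting the conditions which the multiple points impose on $U$ shows that the degree of the subbundle must be close to that of $R^k(\omega_C)$ after all.

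For line bundles of large degree, Ein and Lazarsfeld~\cite{EL} proved semistability on elliptic curves, and Ein and Niu~\cite{EN} gave evidence for the conjecture in higher genus by means of interpolation. Du and Sun~\cite{DS} recently proved the conjecture in characteristic zero: $R^k(L)$ is stable if $\deg L-g-k\geq A(A+1)$, where $A=g(k+1)^2$. For the normal bundle of a general canonical curve, stability was proved in genus $7$ by Aprodu, Farkas and Ortega~\cite{AFO}, and in genus $8$ by Bruns~\cite{Bruns}. Coskun, Larson and Vogt~\cite{CLV} proved semistability for $g\neq 4,6$ in every characteristic, which gives stability when $g\equiv 1,3\pmod 6$. Their survey~\cite{CLVsurvey} lists the remaining cases as an open problem.

Several of our tools have been used before in this subject. Franchetta's conjecture enters one of the proofs in~\cite{CLV}. The specialization to two rational curves is considered in~\cite{AFO}, where it is noted that it bounds the instability of the normal bundle but does not seem to give stability, the slope not being an integer. Calabri, Ciliberto and Miranda~\cite{CCM} used the same curves to compute the rank of the second Gaussian map. Bounding ramification at several points of $\Pro^1$ by the Pl\"ucker formula is a device of Eisenbud and Harris~\cite{EH}.

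\section{Basic facts on subbundles of a trivial bundle}
\label{sec:basic-facts}

In this section $C$ is any smooth, projective, connected curve of genus $g$ over an algebraically closed field, and $\gamma$ is its gonality. Let $V$ be a finite-dimensional vector space. By a subbundle we mean a subsheaf with locally free quotient. We will show that a semistable subbundle of $V\otimes\sO_C$ whose slope is small compared with $\gamma$ has small corank in some $U\otimes\sO_C$.

\begin{lemma}\label{lem:gonality}
  Let $S\subset V\otimes\sO_C$ be a nonzero subbundle with $H^0(S)=0$. Then $\deg S\leq-\gamma$.
\end{lemma}

\begin{proof}
  The dual $S^\vee$ is globally generated. If it had degree zero it would be trivial, and $S$ would have sections. So $\det S^\vee$ is a globally generated line bundle of positive degree, and this degree is at least $\gamma$.
\end{proof}

\begin{proposition}\label{prop:span}
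  Let $S\subset V\otimes\sO_C$ be a nonzero semistable subbundle of rank $r$ and degree $-D$, with $H^0(S)=0$. There is a subspace $U\subset V$ such that $S\subset U\otimes\sO_C$ and
  \[
  \dim U\leq r+\frac{D^2}{r\gamma}.
  \]
\end{proposition}

The argument is the usual one with kernel bundles, as in Butler~\cite{Butler}. See Lange and Newstead~\cite{LN} for related bounds in terms of the gonality sequence.

\begin{proof}
  Take $U$ to be the annihilator of the kernel of $V^\vee\to H^0(S^\vee)$. Then $S\subset U\otimes\sO_C$ and $\dim U\leq h^0(S^\vee)$, so it suffices to bound $h^0(S^\vee)$.

  By Lemma~\ref{lem:gonality}, $D>0$. Put $n=\lceil \gamma r/D\rceil$, and let $L$ be a general line bundle of degree $g-1+n$. Then $h^1(L)=0$ and $h^0(L)=n$. We claim that the multiplication map
  \begin{equation}\label{eq:mult}
    H^0(L)\otimes H^0(S^\vee)\to H^0(S^\vee\otimes L)
  \end{equation}
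  is injective. This is clear if $n=1$. If $n\geq 2$, then $L$ is globally generated, and $R^0(L)$ is a subbundle of $H^0(L)\otimes\sO_C$ of rank $n-1$ with no sections. The kernel of~\eqref{eq:mult} is $\Hom(S,R^0(L))$. By Lemma~\ref{lem:gonality}, applied to its saturation, any nonzero subsheaf of $R^0(L)$ has slope at most
  \[
  -\frac{\gamma}{n-1}<-\frac Dr=\mu(S).
  \]
  Such a sheaf cannot be a quotient of the semistable bundle $S$. This proves the claim.

  Since $S^\vee$ is a quotient of a trivial bundle and $h^1(L)=0$, we have $h^1(S^\vee\otimes L)=0$. Riemann--Roch now gives $n\,h^0(S^\vee)\leq D+rn$. Hence $h^0(S^\vee)\leq r+D/n\leq r+D^2/(r\gamma)$.
\end{proof}

For the rest of the article we fix $k\geq 1$ and put
\[
m=k+1,\qquad N=m(m+1).
\]
Thus $m\geq2$, and $N$ is an even integer with $N\geq 3m$.

\begin{example}\label{ex:Rk}
  Suppose that $\gamma>m$. Then $h^0(\sO_C(mx))=1$ for all $x\in C$, so $h^0(\omega_C(-mx))=g-m$, and $H^0(\omega_C)\otimes\sO_C\to P^k(\omega_C)$ is surjective. The bundle $P^k(\omega_C)$ has a filtration with quotients $\omega_C,\omega_C^{2},\dots,\omega_C^{m}$. Therefore
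  \[
  \rk R^k(\omega_C)=g-m,\qquad \deg R^k(\omega_C)=-N(g-1).
  \]
  A global section of $R^k(\omega_C)$ is a differential vanishing at every point, so it is zero. In particular, Lemma~\ref{lem:gonality} applies to every nonzero subbundle of $R^k(\omega_C)$, and Proposition~\ref{prop:span} applies to every semistable one.
\end{example}

\section{Multiple points on $\Pro^1\times\Pro^1$}
\label{sec:points}

In this section the ground field is $\C$. Let $W=H^0(\Pro^1,\sO(g-1))$, a space of dimension $g$. For a subspace $U\subset W$ and an effective divisor $Q$ on $\Pro^1$, write $U(-Q)$ for the subspace of sections vanishing on $Q$. We fix positive integers $u$, $c$ and $h$ such that
\begin{equation}\label{eq:admissible}
  mh<u\leq g,\qquad ch\leq g+1.
\end{equation}

\begin{lemma}\label{lem:plucker}
  There exist reduced divisors $Q_1,\dots,Q_c$ on $\Pro^1$, each of degree $h$, such that for every $u$-dimensional subspace $U\subset W$ and every $l$ with $1\leq l\leq m$,
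  \begin{equation}\label{eq:plucker}
    \sum_{a=1}^c\codim_U U(-lQ_a)\geq lch-\frac{u(g-u)}{u-mh}.
  \end{equation}
\end{lemma}

\begin{proof}
  The left side of~\eqref{eq:plucker} is a sum of ranks of linear maps, so it is lower semicontinuous in $(U,Q_1,\dots,Q_c)$. The Grassmannian of subspaces $U$ is proper. Hence the tuples of effective divisors of degree $h$ for which~\eqref{eq:plucker} holds for all $U$ and $l$ form an open subset of $(\Pro^h)^c$. It is enough to show that this set is nonempty, as it will then contain a tuple of reduced divisors.

  Take $Q_a=hb_a$, where $b_1,\dots,b_c$ are distinct points. Fix $U$ and $l$, and write $\codim_U U(-lhb_a)=lh-\delta_a$. Let $n_0<\dots<n_{u-1}$ be the orders of vanishing of $U$ at $b_a$. Exactly $lh-\delta_a$ of them are less than $lh$. Therefore $\delta_a\geq0$, and $n_i\geq i+\delta_a$ for all $i\geq lh-\delta_a$. The ramification weight of $U$ at $b_a$ thus satisfies
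  \[
  \sum_i(n_i-i)\geq\delta_a(u-lh)\geq\delta_a(u-mh).
  \]
  The weights at all points of $\Pro^1$ add up to $u(g-u)$, the degree of the Wronskian of $U$. So $\sum_a\delta_a\leq u(g-u)/(u-mh)$, which is~\eqref{eq:plucker}.
\end{proof}

\begin{definition}
  Let $Z$ be a finite set of points of $\Pro^1\times\Pro^1$, and let $U\subset W$. Regard the elements of $H^0(\Pro^1,\sO(cm-1))\otimes U$ as forms of bidegree $(cm-1,g-1)$. We write $\rho_c(Z,U)$ for the codimension, in this space, of the subspace of forms having multiplicity at least $m$ at every point of $Z$.
\end{definition}

\begin{proposition}\label{prop:points}
  Let $Z$ be a general set of $g+1$ points of $\Pro^1\times\Pro^1$. Then for every $u$-dimensional subspace $U\subset W$,
  \begin{equation}\label{eq:points}
    \rho_c(Z,U)\geq\frac{Nch}{2}-\frac{mu(g-u)}{u-mh}.
  \end{equation}
\end{proposition}

The order of the quantifiers matters: in our application, $U$ depends on $Z$ in a way that we do not control.

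\begin{proof}
  Enlarging $Z$ does not decrease $\rho_c(Z,U)$, so we may work with sets of $ch$ points. The number $\rho_c(Z,U)$ is the rank of a restriction map which varies algebraically with $U$ and with the configuration $Z$ of distinct points. By properness of the Grassmannian, the configurations satisfying~\eqref{eq:points} for all $U$ form an open set. We exhibit one of them.

  Let $x$ be an affine coordinate on the first factor, choose distinct numbers $x_1,\dots,x_c$, and take $Q_1,\dots,Q_c$ as in Lemma~\ref{lem:plucker}. Put
  \[
  Z=\bigcup_{a=1}^c\{x_a\}\times Q_a.
  \]
  An element of $H^0(\sO(cm-1))\otimes U$ is a polynomial $f$ in $x$ of degree less than $cm$ with coefficients in $U$. Let $f_{a,j}\in U$ be the coefficient of $(x-x_a)^j$ in its Taylor expansion at $x_a$. By the Chinese remainder theorem, the map sending $f$ to the $f_{a,j}$, for $1\leq a\leq c$ and $0\leq j<m$, is an isomorphism onto $U^{cm}$. The form $f$ has multiplicity at least $m$ at the points of $\{x_a\}\times Q_a$ if and only if $f_{a,j}\in U(-(m-j)Q_a)$ for $0\leq j<m$. Consequently
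  \[
  \rho_c(Z,U)=\sum_{l=1}^m\sum_{a=1}^c\codim_U U(-lQ_a).
  \]
  Summing~\eqref{eq:plucker} over $l$ gives~\eqref{eq:points}.
\end{proof}

\section{The degree estimate}
\label{sec:estimate}

Let $F=\C(\Mg)$, and let $C_F$ be the generic curve of genus $g$ over $F$. From now on $C$ denotes its base extension to an algebraic closure $\bar F$, unless otherwise stated. By the Brill--Noether theorem~\cite[Ch.~V]{ACGH}, the gonality of $C$ is
\[
\gamma=\Big\lfloor\frac{g+3}{2}\Big\rfloor>\frac g2.
\]
We assume that $g\geq 2m$, so that Example~\ref{ex:Rk} applies, and we abbreviate $V=H^0(C,\omega_C)$ and $R^k=R^k(\omega_C)$.

\subsection{Overview}
\label{sec:overview}

The aim of this section is the following bound.

\begin{proposition}\label{prop:estimate}
  Let $S\subset R^k$ be a subbundle of rank $r$ and degree $-D$. Suppose that $S\subset U\otimes\sO_C$ for a subspace $U\subset V$ of dimension $u$. If $c$ and $h$ are positive integers satisfying~\eqref{eq:admissible}, then
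  \[
  D\geq Nch-\frac{2mu(g-u)}{u-mh}-2cm(u-r).
  \]
\end{proposition}

We will choose $c$ bounded in terms of $k$, and $h$ close to $g/c$. When $u-r$ is bounded, the proposition then says roughly that $D\geq Ng-2m(g-u)$. Each dimension removed from $V$ thus saves at most about $2m$ in degree, whereas a destabilizing subbundle would have to save about $N$. We have $N>2m$ precisely because $k\geq1$.

In \S~\ref{sec:model} we extend $R^k$ over a model with totally degenerate reduction. In \S~\ref{sec:node} we examine the extension at a node, and in \S~\ref{sec:specialization} we prove the proposition.

\subsection{A totally degenerate model}
\label{sec:model}

Choose $Z=\{(p_i,q_i):0\leq i\leq g\}\subset\Pro^1\times\Pro^1$ such that the $p_i$ are distinct, the $q_i$ are distinct, and both $Z$ and the transposed set $\{(q_i,p_i)\}$ satisfy the conclusion of Proposition~\ref{prop:points} for each of the finitely many triples $(u,c,h)$ in~\eqref{eq:admissible}. Let $X_1$ and $X_2$ be copies of $\Pro^1$, and let $X$ be the curve obtained by identifying $p_i\in X_1$ with $q_i\in X_2$ for all $i$. It is a stable curve of genus $g$.

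\begin{lemma}\label{lem:model}
  There is a flat projective morphism $\pi:\sC\to\Spec\C[[t]]$, with $\sC$ regular and with special fiber $X$, whose generic fiber is the base extension of $C_F$ along an embedding $F\hookrightarrow\C((t))$.
\end{lemma}

\begin{proof}
  By~\cite{DM}, the moduli stack of stable curves has a smooth \'etale chart at $X$, with local parameters $t_0,\dots,t_{3g-4}$, over which the $i$th node has formal equation $xy=t_i$ for $0\leq i\leq g$. The field $\C((t))$ has infinite transcendence degree over $\C$. So we can choose units $\varepsilon_i\in\C[[t]]$ such that the series $t\varepsilon_i$ are algebraically independent over $\C$. Pull back the universal curve along the arc $t_i=t\varepsilon_i$. The total space is regular because each $t_i$ vanishes to order one. By algebraic independence, the generic point of the arc maps to the generic point of $\Mg$.
\end{proof}

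Let $\sV=H^0(\sC,\omega_\pi)$, where $\omega_\pi$ is the relative dualizing sheaf. This is a free $\C[[t]]$-module of rank $g$, and $V_0=\sV/t\sV$ equals $H^0(X,\omega_X)$. A section of $\omega_X$ which vanishes on one component has no residues at the nodes, and so it vanishes on the other component too. The restriction of $\omega_X$ to either component has degree $g-1$. Therefore restriction gives isomorphisms
\begin{equation}\label{eq:restriction}
  V_0\cong H^0(X_j,\omega_X|_{X_j})\cong W,\qquad j=1,2.
\end{equation}

Let $\sR\subset\sV\otimes\sO_{\sC}$ be the subsheaf of sections whose restriction to the generic fiber has vanishing image in the bundle of principal parts of order $k$. The quotient by $\sR$ is torsion-free. Hence $\sR$ is reflexive, and it is locally free because $\sC$ is a regular surface. The quotient is also free at the generic point of each $X_j$, so that
\[
\sR|_{X_j}\to V_0\otimes\sO_{X_j}
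\]
is injective.

\subsection{Jets at a node}
\label{sec:node}

By~\eqref{eq:restriction} with $j=2$, a local section of $V_0\otimes\sO_{X_1}$ near $p_i$ can be viewed as a section of $\sO_{X_1}\boxtimes\omega_X|_{X_2}$ on a neighborhood of $\{p_i\}\times X_2$ in $X_1\times X_2$.

\begin{lemma}\label{lem:node}
  Viewed in this way, every local section of $\sR|_{X_1}$ near $p_i$ has multiplicity at least $m$ at $(p_i,q_i)$. The same holds with the two components interchanged.
\end{lemma}

\begin{proof}
  Write the completed local ring of $\sC$ at the node as $\C[[x,y]]$ with $t=xy$, where $X_1$ is given by $y=0$ and $X_2$ by $x=0$. The sheaf $\omega_\pi$ is generated by $dx/x$, and the dual relative derivation is $\partial=x\partial_x-y\partial_y$. Let $\eta_1,\dots,\eta_g$ be a basis of $\sV$, and write $\eta_j=f_j\,dx/x$ with $f_j\in\C[[x,y]]$.

  Lift the given section to a germ $\sum_j\eta_j\otimes a_j$ of $\sR$. Then
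  \begin{equation}\label{eq:jets}
    \sum_j a_j\,\partial^lf_j=0\qquad(0\leq l<m).
  \end{equation}
  Indeed, after inverting $t$ these equations express the vanishing of the jet of order $k$, and $t$ is not a zero divisor. A different local generator of $\omega_\pi$ changes~\eqref{eq:jets} by an invertible triangular substitution, so the use of formal coordinates causes no difficulty.

  Introduce a variable $\lambda$, and define Laurent polynomials $G_{\alpha\beta}$ by
  \[
  \sum_j a_j(x,y)\,f_j(\lambda x,\lambda^{-1}y)=\sum_{\alpha,\beta\geq0}G_{\alpha\beta}(\lambda)\,x^\alpha y^\beta.
  \]
  Applying $(\lambda\,d/d\lambda)^l$ to the left side and setting $\lambda=1$ gives the left side of~\eqref{eq:jets}. So each $G_{\alpha\beta}$ vanishes to order at least $m$ at $\lambda=1$. On the other hand, the exponents of $\lambda$ in $G_{\alpha\beta}$ lie between $-\beta$ and $\alpha$. It follows that $G_{\alpha\beta}=0$ whenever $\alpha+\beta<m$.

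  A term $x^\alpha y^\beta\lambda^{-\beta}$ can arise only from the monomial $x^\alpha$ of $a_j$ and the monomial $y^\beta$ of $f_j$. Thus the coefficient of $\lambda^{-\beta}$ in $G_{\alpha\beta}$ is the coefficient of $x^\alpha y^\beta$ in
  \[
  \sum_j a_j(x,0)\,f_j(0,y).
  \]
  This series therefore has no terms of degree less than $m$. It is the expansion of the given section at $(p_i,q_i)$, which proves the first assertion. The second follows by symmetry.
\end{proof}

\subsection{Specialization of subbundles}
\label{sec:specialization}

\begin{proof}[Proof of Proposition~\ref{prop:estimate}]
  The subbundle $S$ and the subspace $U$ are defined over a finite extension of $F$. Extending the embedding of Lemma~\ref{lem:model}, we may regard them as defined over $\C((t^{1/e}))$ for some $e$. Put $A=\C[[t^{1/e}]]$, let $\sC'$ be the minimal resolution of $\sC\times_{\C[[t]]}A$, and let $\sR'$ be the pullback of $\sR$ to $\sC'$. The special fiber of $\sC'$ is reduced. It consists of $X_1$, $X_2$, and chains of rational curves which are contracted to the nodes of $X$.

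  Let $\sS\subset\sR'$ be the saturated subsheaf with generic fiber $S$. It is reflexive, hence locally free. For each component $\Gamma$ of the special fiber, $\sS|_\Gamma\to\sR'|_\Gamma$ is injective, because $\sR'/\sS$ is free at the generic point of $\Gamma$. If $\Gamma$ is contracted, then $\sR'|_\Gamma$ is trivial, and so $\deg\sS|_\Gamma\leq0$. The degrees of $\sS$ on all the components add up to $-D$. Writing $S_j=\sS|_{X_j}$, we obtain
  \begin{equation}\label{eq:two-sides}
    D\geq-\deg S_1-\deg S_2.
  \end{equation}

  The module $\sU=U\cap(\sV\otimes A)$ is a direct summand of $\sV\otimes A$ of rank $u$. Let $U_0\subset V_0$ be its reduction. The map from $\sS$ to $((\sV\otimes A)/\sU)\otimes\sO_{\sC'}$ vanishes on the generic fiber, so it is zero. Hence $S_j$ is a subsheaf of rank $r$ of $U_0\otimes\sO_{X_j}$, and it is contained in $\sR|_{X_j}$.

  Identify $U_0$ with a subspace of $W$ by restriction to $X_2$. By Lemma~\ref{lem:node}, the global sections of $S_1(cm-1)$ are elements of $H^0(\sO(cm-1))\otimes U_0$ with multiplicity at least $m$ at every point of $Z$. Together with Riemann--Roch on $\Pro^1$, this gives
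  \[
  \deg S_1+rcm\leq h^0(S_1(cm-1))\leq ucm-\rho_c(Z,U_0).
  \]
  By our choice of $Z$,
  \[
  -\deg S_1\geq\frac{Nch}{2}-\frac{mu(g-u)}{u-mh}-cm(u-r).
  \]
  The transposed set of points gives the same bound for $S_2$. The proposition now follows from~\eqref{eq:two-sides}.
\end{proof}

\section{Stability}
\label{sec:stability}

We keep the notation of \S~\ref{sec:estimate}. In a family of vector bundles on smooth curves, the fibers which have a subbundle of a given rank and of degree at least a given number form a closed set, by properness of the Quot scheme; see~\cite[\S\S~2.2--2.3]{HL}. It therefore suffices to prove the two theorems for the geometric generic curve $C$.

\subsection{Semistable subbundles}
\label{sec:semistable}

We first combine Propositions~\ref{prop:span} and~\ref{prop:estimate}.

\begin{proposition}\label{prop:semistable}
  Let $\sigma>0$ satisfy $20m\sigma\leq g$. Let $S\subset R^k$ be a nonzero semistable subbundle of rank $r$ and degree $-D$, with $D\leq\sigma r$. Then
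  \[
  D\geq Nr+\frac N4(g-r)-20mN\sigma-40m^2\sigma^2.
  \]
\end{proposition}

\begin{proof}
  Take $U$ as in Proposition~\ref{prop:span}, and put $u=\dim U$. By that proposition, Lemma~\ref{lem:gonality}, and the inequality $\gamma>g/2$,
  \[
  u\geq r\geq\frac D\sigma>\frac g{2\sigma},\qquad
  u-r\leq\frac{\sigma^2r}{\gamma}\leq\frac{2\sigma^2u}{g}.
  \]
  Put $c=\lceil 9mg/u\rceil$ and $h=\lfloor g/c\rfloor$. Since $mg/u\geq1$,
  \[
  c\leq\frac{10mg}{u}<20m\sigma\leq g.
  \]
  So $h\geq1$. Moreover $g-c<ch\leq g$ and $mh\leq mg/c\leq u/9$. In particular~\eqref{eq:admissible} holds. The three terms in Proposition~\ref{prop:estimate} satisfy
  \begin{gather*}
    Nch\geq Ng-20mN\sigma,\\
    \frac{2mu(g-u)}{u-mh}\leq\frac{9m}{4}(g-u)\leq\frac{3N}{4}(g-r),\\
    2cm(u-r)\leq 2m\cdot\frac{10mg}{u}\cdot\frac{2\sigma^2u}{g}=40m^2\sigma^2,
  \end{gather*}
  where the second line uses $N\geq3m$. Substituting these bounds gives the result.
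\end{proof}

\begin{theorem}\label{thm:gap}
  Let $k\geq1$ and $g\geq100(k+2)^6$. If $C$ is a general complex curve of genus $g$, then every subbundle $S\subset R^k(\omega_C)$ of rank $r$, with $1\leq r\leq g/2$, satisfies
  \[
  \deg S\leq-(k+1)(k+2)\,r-\frac g4.
  \]
\end{theorem}

\begin{proof}
  Write $\deg S=-D$, and suppose that $D<Nr+g/4$. By Lemma~\ref{lem:gonality}, $D>g/2$. Hence $Nr>g/4$, and so $D<2Nr$. Let $S'$ be the first step in the Harder--Narasimhan filtration of $S$, of rank $r'$ and degree $-D'$. It is semistable, and $D'/r'\leq D/r$. Therefore
  \begin{equation}\label{eq:first-step}
    D'<2Nr'\qquad\text{and}\qquad D'-Nr'\leq\frac{r'}{r}(D-Nr)<\frac g4.
  \end{equation}

  Apply Proposition~\ref{prop:semistable} to $S'$ with $\sigma=2N$; the condition $40mN\leq g$ holds. Using $r'\leq g/2$, $m\geq2$ and $N\geq6$, we find
  \[
  D'-Nr'\geq\frac{Ng}{8}-180m^2N^2\geq\frac g4+\frac{N}{12}\big(g-2160m^3(m+1)\big).
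  \]
  The function $(m+1)^5/m^3$ is increasing for $m\geq2$, and exceeds $30$ at $m=2$. So $g\geq100(m+1)^6\geq3000m^3(m+1)$. This gives $D'-Nr'\geq g/4$, contrary to~\eqref{eq:first-step}.
\end{proof}

\subsection{Rational subbundles}
\label{sec:rational}

Proposition~\ref{prop:semistable} says nothing useful about subbundles whose corank is bounded in terms of $k$. We exclude these by descent to $F$, using the following result, which was conjectured by Franchetta.

\begin{theorem}[Harer~\cite{Harer}, Arbarello--Cornalba~\cite{AC}]\label{thm:franchetta}
  For $g\geq3$, the group $\Pic C_F$ is generated by the canonical class.
\end{theorem}

\begin{lemma}\label{lem:descent}
  Suppose that $R^k$ is not stable. Then it has a nonzero semistable subbundle $S$ such that
  \[
  \mu(S)\geq\mu(R^k)\qquad\text{and}\qquad-\deg S\leq(N-2)(g-1).
  \]
\end{lemma}

\begin{proof}
  Suppose first that $R^k$ is a direct sum of two or more stable bundles of the same slope. Let $S$ be a summand of least rank. Then $-\deg S\leq N(g-1)/2\leq(N-2)(g-1)$.

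  In the remaining cases we choose $S$ canonically. If $R^k$ is not semistable, let $S$ be the first step in its Harder--Narasimhan filtration. If $R^k$ is semistable, let $S$ be its socle, that is, the sum of its stable subbundles of slope $\mu(R^k)$; see~\cite[\S\S~1.3 and~1.5]{HL}. The socle is a direct sum of stable bundles of that slope, so it is not all of $R^k$. In both cases $S$ is a proper nonzero semistable subbundle with $\mu(S)\geq\mu(R^k)$. As $\mu(R^k)<0$, it follows that
  \[
  -\deg S<-\deg R^k=N(g-1).
  \]

  The bundle $R^k$ is defined over $F$, and by uniqueness $S$ is preserved by the Galois group of $\bar F/F$. So $S$ descends to a subbundle on $C_F$. Applying Theorem~\ref{thm:franchetta} to its determinant, we see that $\deg S$ is divisible by $2g-2$. So is $N(g-1)$, since $N$ is even. Therefore $-\deg S\leq N(g-1)-(2g-2)$.
\end{proof}

\begin{theorem}\label{thm:stable}
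  Let $k\geq1$ and $g\geq100(k+2)^6$. If $C$ is a general complex curve of genus $g$, then $R^k(\omega_C)$ is stable.
\end{theorem}

\begin{proof}
  Suppose not, and let $S$ be as in Lemma~\ref{lem:descent}, of rank $r$ and degree $-D$. Then
  \begin{equation}\label{eq:two-bounds}
    \frac Dr\leq\frac{N(g-1)}{g-m}\qquad\text{and}\qquad D\leq(N-2)(g-1)\leq Ng-2g.
  \end{equation}
  Since $g\geq m^2$, the first inequality gives $D\leq(m+1)^2r$. We may thus apply Proposition~\ref{prop:semistable} with $\sigma=(m+1)^2$. As $m+1\geq3$,
  \[
  20mN\sigma+40m^2\sigma^2\leq20(m+1)^5+40(m+1)^6\leq47(m+1)^6,
  \]
  and we obtain
  \begin{equation}\label{eq:lower}
    D\geq\frac{Ng}{4}+\frac{3Nr}{4}-47(m+1)^6.
  \end{equation}
  The inequalities~\eqref{eq:two-bounds} also show that
  \[
  Nr\geq D-\frac{(m-1)D}{g-1}\geq D-Nm.
  \]
  Substituting this into~\eqref{eq:lower} and solving for $D$, we get
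  \[
  D\geq Ng-3Nm-188(m+1)^6\geq Ng-189(m+1)^6.
  \]
  Comparison with the second inequality in~\eqref{eq:two-bounds} yields $2g\leq189(m+1)^6$. This contradicts $g\geq100(m+1)^6$.
\end{proof}

\section{Closing remarks}
\label{sec:closing-remarks}

Some lower bound on the genus is necessary in Theorem~\ref{thm:stable}: the normal bundle of a general canonical curve of genus $4$, $5$ or $6$ is not stable~\cite{CLV}. We do not expect our bound to be sharp, and it would be interesting to know whether $R^k(\omega_C)$ is stable for all $k\leq g-2$ apart from finitely many pairs $(g,k)$. The method used here cannot reach such a statement, because Proposition~\ref{prop:span} gives no information once the square of the slope exceeds the gonality, that is, once $k$ has order $g^{1/4}$.

Although \S~\ref{sec:basic-facts} uses only the gonality, large gonality does not imply stability. Let $f:C\to B$ be a double cover of a general curve $B$ of genus $b$. Then $\omega_C=f^*L$ for a line bundle $L$ of degree $g-1$ with $h^0(L)=g-b$. The subsheaf $f^*R^k(L)$ of $R^k(\omega_C)$ has rank $g-b-m$ and degree at least $-2m(g-1)-2m(m-1)(b-1)$. Suppose that $g\to\infty$ and that $b/g$ tends to a positive number smaller than $k/(3k+2)$. Then this subsheaf eventually destabilizes $R^k(\omega_C)$, while the gonality of $C$ is at least that of $B$ and so grows linearly with $g$. We do not know whether $R^k(\omega_C)$ is stable for every curve of large genus and maximal Clifford index, even when $k=1$.

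\end{document}
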